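# The Cauchy problem for inviscid and fractional Burgers equations driven by noise rougher than white

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theory of stochastic conservation laws requires a forcing that is regular in space. We remove this requirement for the Burgers equation on the torus, and for its gradient form in every dimension. For every spatially homogeneous Wiener forcing with values in $H^{-1}$, all approximations by viscosity and smooth noise converge to the same limit. In one dimension this covers every derivative of space-time white noise of order less than $1/2$. A fractional dissipation of sufficiently low order is allowed. The main tool is a continuous dependence estimate on the noise that is uniform in the viscosity. It comes from the log-concavity of the noise seen from a random characteristic. We also obtain convergence rates and the exact regularity exponent of the limit.

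## 1. Introduction

A randomly forced conservation law is usually solved by adding viscosity and then removing it. The standard proofs that this procedure has a unique limit need a forcing that is a regular function of space. Many natural forcings are not functions at all. We show that, for the Burgers equation, the limit exists and is unique for a large class of them.

Let $(\Omega,\mathbb P,\mathcal F,\{\mathcal F_t\})$ carry a cylindrical Wiener process $W$ on $L^2(\mathbb T^d)$, where $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. For a real function $b\in L^2(\mathbb T^d)$, put
$$B(t,x)=\langle b(\cdot-x),W(t)\rangle .$$
Every spatially homogeneous Wiener process in $L^2(\mathbb T^d)$ has the law of such a $B$. On $[0,T]\times\mathbb T^d$ we consider
$$du+\tfrac12\nabla|u|^2\,dt+a\,\mathcal L_\lambda[u]\,dt=\nu\Delta u\,dt+d\nabla B,\qquad u(0)=\nabla h_0, \tag{1.1}$$
where $a,\nu\ge0$ and
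$$\mathcal L_\lambda[f](x)=(-\Delta)^\lambda f(x)=c_\lambda\int_{\mathbb R^d}\frac{f(x)-f(x+e)}{|e|^{d+2\lambda}}\,de .$$
The case of main interest is $\nu=0$.

**Remark 1.1.**

(a) For $d=1$, (1.1) is a scalar fractional conservation law. The choice $\hat b(k)=|k|^{\mu-1}$ for $k\ne0$ gives, in law, a multiple of the forcing $|\partial_x|^\mu\dot W$. The condition $b\in L^2$ then reads $\mu<1/2$.

(b) The condition $b\in L^2$ is exactly the one under which the *linear viscous* equation $du=\Delta u\,dt+d\nabla B$ has an $L^2$-valued solution. Our results show that it also suffices for the inviscid limit of the nonlinear equation.

(c) In the setting of (a), scaling predicts velocities of size $\ell^{-2\mu/3}$ at length $\ell$. White noise ($\mu=0$) is thus the borderline case. For $\mu>0$ the small scales dominate, and the mean energy of the solution is infinite (Theorem 2.6).

### 1.1. Stochastic Balance Laws

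E, Khanin, Mazel and Sinai [10] studied the inviscid Burgers equation with spatially smooth noise; see [12] for a recent inviscid limit on the whole space. Entropy and kinetic theories for general fluxes are due to Feng and Nualart [11] and to Debussche and Vovelle [7], among others. Bhauryal, Koley and Vallet [3] treated fractional dissipation with multiplicative Lévy noise. They proved well-posedness, continuous dependence, and rates for vanishing viscosity and vanishing non-local regularization. Their paper is our starting point.

All these theories use function-valued noise. For $\nu>0$, space-time white noise can be handled [6], but the bounds degenerate as $\nu\to0$. The scaling exponents for power-law forcing were predicted by Medina, Hwa, Kardar and Zhang [13].

The closest rigorous works concern the variational problem behind (1.1), in discrete time.

- Otto, Palmieri and Wagner [15] and Otto and Palmieri [14] treat a Brownian potential, which corresponds to $\mu=0$. They identify the logarithmic divergence of the minimal action, and [15] proves tightness of the minimizers.
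- Dembin, Elboim and Peled [9] determine the fluctuation exponents for fractional Brownian potentials.

These results bound the size of the fluctuations. They do not prove convergence as the cut-off is removed.

### 1.2. Formulation of the Limit Problem

With $u=\nabla h$, problem (1.1) becomes
$$dh+\tfrac12|\nabla h|^2dt+a\,\mathcal L_\lambda[h]\,dt=\nu\Delta h\,dt+dB,\qquad h(0)=h_0. \tag{1.2}$$
Call the pair $(\nu,b)$ *regular* if $0<\nu\le1$ and $b$ is a trigonometric polynomial. In that case (1.2) has a unique pathwise classical solution $h_{\nu,b}$ (Appendix A).

The spatial mean of $h$ may diverge when the regularization is removed, but it does not affect $u$. We therefore identify potentials that differ by a function of time. We measure distances by
$$\mathrm d_p(h,h')=\Big\|\sup_{t\le T}\operatorname{osc}\big(h(t)-h'(t)\big)\Big\|_{L^p(\Omega)},\qquad \operatorname{osc}f=\max f-\min f .$$

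**Definition 1.1 (Limit solution).** Fix $s\ge0$, $b\in H^s(\mathbb T^d)$ and $\nu\in[0,1]$. A sequence of regular pairs $(\nu_n,b_n)$ is *admissible* if $\nu_n\to\nu$, $b_n\to b$ in $L^2$, and $(b_n)$ is bounded in $H^s$. We call $h$, or $u=\nabla h$, a *limit solution* if $\mathrm d_2(h_{\nu_n,b_n},h)\to0$ for **every** admissible sequence.

For $d=1$, $\nu=0$ and smooth $b$, such approximations converge to the entropy solution [1, 10], so the two notions agree.

### 1.3. Scope and Outline of the Paper

We prove the following.

(a) A limit solution exists for every $b\in L^2$, in every dimension.

(b) It depends continuously on $b$ in the $L^2$ norm, uniformly in $\nu$.

(c) Vanishing viscosity and vanishing non-local regularization both converge to it.

(d) For power-law noise, its regularity exponent is the one predicted in [13].

All four rest on Proposition 3.1. A noise that is white in time keeps its law when translated along any deterministic path. This symmetry is used in [2, 8, 9, 15]. We translate instead along the random characteristic itself. Because the kinetic energy is quadratic, the translated noise has a Gaussian density multiplied by a log-concave function. Its linear functionals therefore fluctuate no more than Gaussian ones, however large their means are.

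Section 2 states the results, and Sections 3–7 prove them. The appendices collect standard facts on the viscous problem and the fractional operator.

## 2. Technical Framework and Statement of the Main Results

We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, with $2\le p<\infty$, and $[\cdot]_\beta$ for the spatial Hölder seminorm. The projection onto the space $\mathcal P_n$ of real trigonometric polynomials with frequencies $|k|\le n$ is denoted by $P_n$. We fix $s\in[0,1/2]$ and $M\ge1$, and set
$$\beta_s=\tfrac23(1+s),\qquad z=2-\beta_s=\tfrac23(2-s).$$
The following assumptions hold throughout.

- **(A1)** $h_0$ is deterministic and periodic, with Lipschitz constant at most $M$.
- **(A2)** $\|b\|_{H^s}\le M$.
- **(A3)** $0\le a\le M$ and $0<2\lambda<\beta_s$.

The value $s=0$ is allowed, and $\lambda$ plays no role if $a=0$. Constants $C$ depend on $d,T,M,s,\lambda$ and on the exponents in the statement at hand. They never depend on $\nu$, on $a$, or on the degree of $b$.

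**Theorem 2.1 (Bounds for Viscous Solutions).** *For every $\beta\in(0,\beta_s)$ there is $\alpha>0$ such that, for all regular $(\nu,b)$ and all $p$, the solution $h=h_{\nu,b}$ satisfies*
$$\Big\|\sup_{t\le T}[h(t)]_\beta+\sup_{0\le\tau<t\le T}\frac{[h(t)-h(\tau)]_\beta}{(t-\tau)^\alpha}\Big\|_p\le C. \tag{2.1}$$

**Theorem 2.2 (Existence and Uniqueness).** *For every $\nu\in[0,1]$ there is exactly one limit solution $h_{\nu,b}$. It is adapted and satisfies (2.1). Along every admissible sequence, the velocities converge in $L^p(\Omega;C([0,T];C^{\beta-1}))$ for all $p$ and all $\beta<\beta_s$.*

*If $\tilde h$ is the limit solution with initial datum $\tilde h_0$, then almost surely, for all $t$,*
$$\operatorname{osc}(h(t)-\tilde h(t))\le\operatorname{osc}(h_0-\tilde h_0).$$
*If $d=1$, then $u(t)-\tilde u(t)$ is a measure of total variation at most $\|u(0)-\tilde u(0)\|_{L^1}$.*

**Theorem 2.3 (Continuous Dependence Estimate).** *There is $\theta>0$ such that, for all $b,b'$ satisfying (A2), all $\nu,\nu'\in[0,1]$ and all $n\ge1$,*
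$$\mathrm d_p(h_{\nu,b},h_{\nu,b'})\le C\|b-b'\|_{L^2}^{\theta}, \tag{2.2}$$
$$\mathrm d_p(h_{\nu,b},h_{\nu',b})\le C\|b-P_nb\|_{L^2}^{\theta}+Cn^{9+3d/2}|\nu-\nu'|^{1/4}. \tag{2.3}$$
*If $a=0$, every $\theta<1$ is allowed.*

**Corollary 2.4 (Rate of Convergence).** *We have $\mathrm d_p(h_{\nu,b},h_{0,b})\to0$ as $\nu\to0$. If $s>0$, this distance is at most $C\nu^{\theta'}$ for some $\theta'>0$.*

**Theorem 2.5 (Vanishing Non-Local Regularization).** *Let $h^a$ be the limit solution with coefficient $a$, the other data being fixed. Then $\mathrm d_p(h^a,h^0)\le Ca$.*

**Theorem 2.6 (Exact Regularity).** *Let $\nu=a=0$ and $h_0=0$. Let $\hat b(0)=0$ and $\hat b(k)=|k|^{-d/2-s_0}$ for $k\neq0$, where $0<s_0\le1/2$. For every $t\in(0,T]$, the quantity $\mathbb E\|u(t)\|^2_{H^{\beta-1}}$ is finite if $\beta<\beta_{s_0}$ and infinite if $\beta>\beta_{s_0}$.*

**Remark 2.1.** Take $d=1$ and the forcing $|\partial_x|^\mu\dot W$ with $0\le\mu<1/2$. The theorems apply for all $\lambda<1/2-\mu/3$, and the regularity exponent of $u$ is $-2\mu/3$.

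In general, (1.2) shows that the mean-free part of $\frac12|\nabla h_{\nu_n,b_n}|^2$ converges as a distribution. The limit solution satisfies (1.1) with this distribution in place of $\frac12|u|^2$.

**Remark 2.2.** The method uses the quadratic flux and additive Gaussian noise, so it does not cover the general fluxes or the jump noise of [3]. We do not claim that $b\in L^2$ is necessary, or that the viscosity rate is optimal.

## 3. Proof of Theorem 2.2: Existence and Uniqueness

In Subsections 3.1–3.4 all pairs $(\nu,b)$ are regular. Subsections 3.3–3.5 use Theorem 2.1. Its proof, in Section 6, relies only on Subsections 3.1 and 3.2.

### 3.1. The basic inequality

Fix $0\le\tau<t\le T$ and put $r=t-\tau$. Let $\gamma$ be $\sqrt{2\nu}$ times a standard Brownian bridge in $\mathbb R^d$ from $(\tau,0)$ to $(t,0)$. It is independent of $W$, and $\mathbf E$ denotes the average over $\gamma$. For continuous $v:[\tau,t]\to\mathcal P_n$, define
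$$G[v]=-2\nu\log\mathbf E\exp\Big(-\frac1{2\nu}\int_\tau^t\langle v_\sigma(\cdot-\gamma_\sigma),dW_\sigma\rangle\Big).$$

**Proposition 3.1.** *Let $D=G[v]-G[v']$. For every $\zeta\in\mathbb R$,*
$$\mathbb E\,e^{\zeta(D-\mathbb ED)}\le\exp\Big(\frac{\zeta^2}2\int_\tau^t\|v_\sigma-v'_\sigma\|_{L^2}^2\,d\sigma\Big).$$
*In particular, $\|D-\mathbb ED\|_p\le C\big(\int_\tau^t\|v_\sigma-v'_\sigma\|_{L^2}^2d\sigma\big)^{1/2}$.*

We use Prékopa's theorem [16]: if $f$ is log-concave on $\mathbb R^j\times\mathbb R^l$, then $x\mapsto\int f(x,y)\,dy$ is log-concave. Step 4 below is a standard consequence of it, closely related to the inequalities of Brascamp and Lieb [4].

*Proof.* **Step 1** (Discretization). Let $t_i=\tau+ir/N$, and replace the stochastic integral by
$$\sum_{i=1}^N\langle v_{t_i}(\cdot-\gamma_{t_i}),W_{t_i}-W_{t_{i-1}}\rangle .$$
These sums converge to the integral in mean square with respect to $(W,\gamma)$. Given $\gamma$, they are centred Gaussian with bounded variance. Hence their exponentials converge in every $L^p$. By Jensen's inequality, the $\mathbf E$-averages of these exponentials have bounded negative moments. The discretized $G$ thus converges to $G$ in $L^1(\Omega)$, and by Fatou's lemma it suffices to treat the discrete problem.

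The vector $\xi=\big(\sqrt{N/r}\,P_n(W_{t_i}-W_{t_{i-1}})\big)_{i\le N}$ is a standard Gaussian in the Euclidean space $\mathcal P_n^N$. Call its density $\varphi$. For $\gamma=(\gamma_1,\dots,\gamma_{N-1})\in\mathbb R^{d(N-1)}$, with $\gamma_0=\gamma_N=0$, put
$$K(\gamma)=\frac N{2r}\sum_{i=1}^N|\gamma_i-\gamma_{i-1}|^2,\qquad R_\gamma\xi=\big(\xi_i(\cdot+\gamma_i)\big)_{i\le N}.$$
The maps $R_\gamma$ are orthogonal, and $R_{\gamma+\psi}=R_\psi R_\gamma$. With $\mathbf v=(\sqrt{r/N}\,v_{t_i})_{i\le N}$, the discretized $G[v]$ equals, up to an additive constant,
$$G(\mathbf v)=-2\nu\log\int\exp\Big(-\frac{K(\gamma)+\mathbf v\cdot R_\gamma\xi}{2\nu}\Big)d\gamma .$$

**Step 2** (Interpolation). Put $\mathbf w=\mathbf v-\mathbf v'$ and $\mathbf v_\vartheta=\mathbf v'+\vartheta\mathbf w$. Let $p_\vartheta(\gamma|\xi)$ be the probability density in $\gamma$ proportional to the integrand in $G(\mathbf v_\vartheta)$. Let $Q_\vartheta$ be the law of $(\gamma,\xi)$ with density $\varphi(\xi)p_\vartheta(\gamma|\xi)$. Setting $\eta=R_\gamma\xi$ and differentiating in $\vartheta$, we get
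$$G(\mathbf v)-G(\mathbf v')=\int_0^1E_{Q_\vartheta}[\,\mathbf w\cdot\eta\mid\xi\,]\,d\vartheta .$$
The $\xi$-marginal of every $Q_\vartheta$ is $\varphi$. By Jensen's inequality, it is enough to prove for each $\vartheta$ that
$$E_{Q_\vartheta}\exp\big(\zeta(\mathbf w\cdot\eta-E_{Q_\vartheta}\mathbf w\cdot\eta)\big)\le e^{\zeta^2|\mathbf w|^2/2}. \tag{3.1}$$

**Step 3** (The noise seen from the path). The map $(\gamma,\xi)\mapsto(\gamma,\eta)$ preserves Lebesgue measure, and $\varphi(\xi)=\varphi(\eta)$. In the normalizing integral of $p_\vartheta$, write the integration variable as $\gamma+\psi$. This gives $p_\vartheta(\gamma|\xi)=e^{-U(\gamma,\eta)}$, where
$$U(\gamma,\eta)=\log\int\exp\Big(-\frac{K(\gamma+\psi)-K(\gamma)+\mathbf v_\vartheta\cdot(R_\psi\eta-\eta)}{2\nu}\Big)d\psi .$$
Since $K$ is quadratic, the exponent is an affine function of $(\gamma,\eta)$ for each $\psi$. By Hölder's inequality, $U$ is jointly convex. Under $Q_\vartheta$, the pair $(\gamma,\eta)$ has density $\varphi(\eta)e^{-U(\gamma,\eta)}$.

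**Step 4** (Conclusion). Completing the square, we find
$$\Gamma(\zeta):=e^{-\zeta^2|\mathbf w|^2/2}E_{Q_\vartheta}e^{\zeta\mathbf w\cdot\eta}=\iint\varphi(\eta-\zeta\mathbf w)\,e^{-U(\gamma,\eta)}\,d\gamma\,d\eta .$$
The function $\Gamma$ is finite and smooth because $|\eta|=|\xi|$. The integrand is log-concave in $(\zeta,\gamma,\eta)$, so $\log\Gamma$ is concave by Prékopa's theorem. Moreover $\Gamma(0)=1$ and $\Gamma'(0)=E_{Q_\vartheta}\mathbf w\cdot\eta$. Hence $\log\Gamma(\zeta)\le\zeta\,\Gamma'(0)$, which is (3.1). ∎

### 3.2. The solution kernel

For a continuous path $\chi$ on $[\tau,t]$, let $\Phi^\chi=G[v]$ with $v_\sigma=b(\cdot-\chi_\sigma)$. Write $\Phi(x,y)=\Phi^\chi$ when $\chi$ is the affine path from $x$ to $y$. Translating $W$ along $\chi$ preserves its law, so $m=\mathbb E\Phi^\chi$ does not depend on $\chi$. Primes will refer to a second coefficient $b'$ satisfying (A2).

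Let $S=S_{\tau,t}$ be the solution operator of (1.2) with $a=0$. Let $\mathcal N_y$ be the Gaussian law with mean $y$ and covariance $2\nu rI$. By Appendix A and the Gibbs variational principle, for continuous periodic $\phi$,
$$\begin{aligned}S\phi(y)&=-2\nu\log\int e^{-(\phi(x)+\Phi(x,y))/2\nu}\,\mathcal N_y(dx)\\&=\min_\varrho\big\{\varrho\big(\phi+\Phi(\cdot,y)\big)+2\nu\operatorname{Ent}(\varrho|\mathcal N_y)\big\}.\end{aligned} \tag{3.2}$$
The minimum is over probability measures on $\mathbb R^d$. It is attained at
$$\pi_y(dx)\propto e^{-(\phi(x)+\Phi(x,y))/2\nu}\mathcal N_y(dx).$$
In particular, $\operatorname{osc}(S\phi-S\tilde\phi)\le\operatorname{osc}(\phi-\tilde\phi)$.

For the full equation put $V=-a\mathcal L_\lambda[h]$. Let $\pi_y^{\sigma,t}$ be the minimizing measure for $S_{\sigma,t}h(\sigma)(y)$. Appendix A gives the Duhamel formula
$$h(t,y)=S_{\tau,t}h(\tau)(y)+\int_\tau^t\pi_y^{\sigma,t}\big(V(\sigma,\cdot)\big)\,d\sigma . \tag{3.3}$$

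**Lemma 3.2.** *With $\ell=|x-x'|+|y-y'|$,*
$$\|\Phi(x,y)-\Phi'(x,y)-m+m'\|_p\le C\sqrt r\,\|b-b'\|_{L^2}, \tag{3.4}$$
$$\|\Phi(x,y)-\Phi(x',y')\|_p\le C\sqrt r\,\ell^s, \tag{3.5}$$
$$\|\Phi(x,y)-\Phi(x',y')\|_p\le C\sqrt\ell . \tag{3.6}$$

*Proof.* The first two bounds follow from Proposition 3.1 and the inequality $\|b(\cdot-e)-b\|_{L^2}\le C|e|^s$. The proposition also gives, for any two paths,
$$\|\Phi^\chi-\Phi^{\tilde\chi}\|_p\le C\,\big|\{\sigma:\chi_\sigma\ne\tilde\chi_\sigma\}\big|^{1/2}. \tag{3.7}$$
This proves (3.6) when $\ell\ge\min(r,1)$.

Now let $x'=x$ and $y'=y+e$, with $0<|e|=\ell<\min(r,1)$. Let $\chi$ and $\chi_1$ be the affine paths from $x$ to $y$ and to $y+e$. Put
$$\chi_2(\sigma)=\chi(\sigma)+e\,(\sigma-t+\ell)_+/\ell,\qquad \psi=\chi_1-\chi_2 .$$
Then $\psi$ vanishes at both ends, and $\int|\dot\psi|^2\le\ell$. The Cameron–Martin formula for the bridge shows that
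$$f(\vartheta)=\Phi^{\chi_2+\vartheta\psi}-\frac{\vartheta^2}2\int|\dot\psi|^2$$
is $-2\nu$ times the logarithm of a Laplace transform in $\vartheta$. So $f$ is concave, and $f(1)-f(0)\le(f(0)-f(-\Theta))/\Theta$ for $\Theta>0$. That is,
$$\Phi^{\chi_1}-\Phi^{\chi_2}\le\frac{\Phi^{\chi_2}-\Phi^{\chi_2-\Theta\psi}}{\Theta}+\frac{(1+\Theta)\ell}2 .$$
Take $\Theta=\ell^{-1/2}$. By (3.7), the right side has norm at most $C\sqrt\ell$, and so does $\Phi^{\chi_2}-\Phi^\chi$.

This bounds the positive part of $\Phi(x,y+e)-\Phi(x,y)$. Exchanging $y$ and $y+e$ bounds the negative part. Increments in $x$ are treated in the same way, with the ramp placed at the initial time. ∎

For a function $\Psi$ on $\mathbb R^d\times\mathbb R^d$, put
$$|\Psi|_*=\sup_{x,y}\frac{|\Psi(x,y)|}{1+|x-y|}.$$

**Lemma 3.3.** *Let $\Psi$ be a continuous random field, invariant under $(x,y)\mapsto(x+k,y+k)$ for $k\in\mathbb Z^d$. Suppose that, for every $p$, it satisfies (3.6) and $\|\Psi(x,y)\|_p\le C\varepsilon$, where $\varepsilon\le C$. Then $\big\||\Psi|_*\big\|_p\le C\varepsilon^{1-\kappa}$ for every $\kappa\in(0,1)$.*

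*Proof.* Interpolating the two hypotheses bounds the increments of $\Psi$ by $C\varepsilon^{1-\kappa}\ell^{\kappa/2}$ in every $L^p$. Take $p$ large. By Kolmogorov's criterion, the supremum of $|\Psi|$ on each cube $(k+[0,1]^d)\times[0,1]^d$ has norm at most $C\varepsilon^{1-\kappa}$. Now sum the $p$-th powers over $k\in\mathbb Z^d$ with weights $(1+|k|)^{-p}$. ∎

Taking $b'=0$ in (3.4), we obtain
$$X:=|\Phi-m|_*,\qquad \|X\|_p\le Cr^{1/4}. \tag{3.8}$$

**Lemma 3.4.** *For every continuous periodic $\phi$ and every $y$,*
$$\pi_y(|x-y|)\le C(1+X), \tag{3.9}$$
$$\pi_y(|x-y|^2)^{1/2}\le C\sqrt r\,(1+\operatorname{osc}\phi+X). \tag{3.10}$$

*Proof.* Condition $\pi_y$ on the class of $x$ modulo $\mathbb Z^d$. The function $\phi$ is constant on this class. Choose a representative $\bar x$ with $|\bar x-y|\le\sqrt d$. The weight of $x$ relative to $\bar x$ is at most
$$\exp\Big(-\frac1{2\nu}\Big[\frac{|x-y|^2-d}{2r}-X(2+\sqrt d+|x-y|)\Big]\Big).$$
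Once $|x-y|\ge C(1+X)$, this is at most $e^{-|x-y|^2/8T}$. Summing over the class gives (3.9).

Next, comparing with $\varrho=\mathcal N_y$ in (3.2) gives
$$2\nu\operatorname{Ent}(\pi_y|\mathcal N_y)\le(\mathcal N_y-\pi_y)\big(\phi+\Phi(\cdot,y)\big).$$
Apply the entropy inequality to $|x-y|^2/(8\nu r)$, whose exponential has $\mathcal N_y$-mean $2^{d/2}$. We get
$$\frac{\pi_y(|x-y|^2)}{4r}\le d\nu+(\mathcal N_y-\pi_y)\big(\phi+\Phi(\cdot,y)\big). \tag{3.11}$$
With $q=\pi_y(|x-y|^2)^{1/2}$, the right side is at most $d+\operatorname{osc}\phi+X(C+q)$. This implies (3.10). ∎

### 3.3. Comparison of two noises

**Lemma 3.5.** *Estimate (2.2) holds for regular pairs.*

*Proof.* Let $\varepsilon=\|b-b'\|_{L^2}$ and $f=h-h'$. By Theorem 2.1 we may assume $0<\varepsilon\le1$.

**Step 1** (The case $a=0$). Use the minimizer for $S$ as a competitor for $S'$ in (3.2), and conversely. Together with (3.9), this gives, simultaneously for all $\phi$,
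$$\operatorname{osc}(S_{\tau,t}\phi-S'_{\tau,t}\phi)\le\mathcal E_{\tau,t}:=C(1+X+X')\,|\Phi-\Phi'-m+m'|_* .$$
Lemmas 3.2 and 3.3 give $\|\mathcal E_{\tau,t}\|_p\le C\varepsilon^{1-\kappa}$. If $a=0$, it follows that $\|\operatorname{osc}f(t)\|_p\le C\varepsilon^{1-\kappa}$ for each $t$.

**Step 2** (The case $a>0$). Fix $\beta\in(2\lambda,\beta_s)$. By Theorem 2.1 and Appendix B,
$$|V(\sigma,x)-V(t,y)|\le Z\big(|x-y|^{\beta-2\lambda}+|t-\sigma|^\alpha\big),\qquad\|Z\|_p\le C .$$
Insert this in (3.3) and use (3.10). With $r=t-\tau$ and $\alpha_0=\min(\alpha,\beta/2-\lambda)$, we obtain
$$h(t)+ra\,\mathcal L_\lambda[h(t)]=S_{\tau,t}h(\tau)+\mathcal R,\qquad\big\|\sup_y|\mathcal R|\big\|_p\le Cr^{1+\alpha_0}.$$
The same holds for $h'$, with a remainder $\mathcal R'$.

Since $\mathcal L_\lambda$ is nonnegative at a maximum and nonpositive at a minimum, $\operatorname{osc}g\le\operatorname{osc}(g+ra\,\mathcal L_\lambda[g])$. Therefore
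$$\operatorname{osc}f(t)\le\operatorname{osc}f(\tau)+\mathcal E_{\tau,t}+\operatorname{osc}(\mathcal R-\mathcal R').$$
Divide $[0,t]$ into $J=\lceil\varepsilon^{-1/4}\rceil$ equal intervals and add these inequalities. Taking $\kappa=1/2$, we find
$$\|\operatorname{osc}f(t)\|_p\le C\big(J\varepsilon^{1/2}+J^{-\alpha_0}\big)\le C\varepsilon^{\min(1,\alpha_0)/4}.$$

**Step 3** (Supremum in time). In both cases $\|\operatorname{osc}f(t)\|_p\le C\varepsilon^{\theta_1}$ for all $p$, where $\theta_1$ is arbitrarily close to $1$ if $a=0$. Interpolation with (2.1) gives
$$\|\operatorname{osc}(f(t)-f(\tau))\|_p\le C\varepsilon^{\theta_1(1-\kappa)}|t-\tau|^{\alpha\kappa}.$$
Since $f(0)=0$, Kolmogorov's criterion yields (2.2) with $\theta=\theta_1(1-\kappa)$. ∎

### 3.4. Comparison of two viscosities

**Lemma 3.6.** *If $b\in\mathcal P_n$ and $\nu,\nu'\in(0,1]$, then*
$$\mathrm d_p(h_{\nu,b},h_{\nu',b})\le Cn^{9+3d/2}|\nu-\nu'|^{1/4}.$$

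*Proof.* We double the variables, as in [5]. Write $h,h'$ for the two solutions, and put $w=h-B$, $w'=h'-B$ and
$$\Lambda=1+\sup_{t\le T}\big(\|B(t)\|_{C^3}+[h(t)]_{1/2}+[h'(t)]_{1/2}\big).$$
Since $\|B(t)\|_{C^3}\le Cn^{3+d/2}\|B(t)\|_{L^2}$, Theorem 2.1 gives $\|\Lambda\|_p\le Cn^{3+d/2}$.

For $\delta\in(0,1]$ let
$$\mathfrak m(t)=\max_{x,y}\Big\{w(t,x)-w'(t,y)-\frac{|x-y|^2}{2\delta}\Big\}.$$
Then $\mathfrak m(0)\le C\delta$. At a maximum point $(x,y)$ we have the following four facts.

- Comparison with $(x,x)$ gives $|x-y|\le C(\Lambda\delta)^{2/3}$.
- The gradients satisfy $\nabla w(x)=\nabla w'(y)=(x-y)/\delta$.
- Comparison with $(x+e,y+e)$ gives $\mathcal L_\lambda[w](x)\ge\mathcal L_\lambda[w'](y)$.
- Second derivatives in the directions $(\sqrt\nu\,e_i,\sqrt{\nu'}\,e_i)$ give $\nu\Delta w(x)-\nu'\Delta w'(y)\le d\,|\nu-\nu'|/\delta$.

Subtract the two equations (A.1). For almost every $t$,
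$$\begin{aligned}\frac{d\mathfrak m}{dt}&\le C\Lambda\frac{|x-y|^2}\delta+C\Lambda^2|x-y|+C\Lambda\frac{|\nu-\nu'|}\delta\\&\le C\Lambda^3\Big(\delta^{1/3}+\frac{|\nu-\nu'|}\delta\Big).\end{aligned}$$
Choose $\delta=|\nu-\nu'|^{3/4}$, integrate in time, and note that $h-h'\le\mathfrak m$. Exchanging the two solutions gives the opposite bound. ∎

### 3.5. Passage to the limit

Let $(\nu_j,b_j)$ be admissible, and enlarge $M$ so that every $b_j$ satisfies (A2). For each $n$, Lemmas 3.5 and 3.6 give
$$\mathrm d_p(h_{\nu_i,b_i},h_{\nu_j,b_j})\le C\|b_i-P_nb\|_{L^2}^\theta+C\|b_j-P_nb\|_{L^2}^\theta+Cn^{9+3d/2}|\nu_i-\nu_j|^{1/4}.$$
Let $i,j\to\infty$ and then $n\to\infty$. The sequence is Cauchy, so it converges to an adapted continuous process. Two admissible sequences can be interlaced into one, so their limits agree. This proves existence and uniqueness.

The bound (2.1) passes to the limit by Fatou's lemma. For $\beta<\beta'<\beta_s$ we have
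$$[g]_\beta\le C(\operatorname{osc}g)^{1-\beta/\beta'}[g]_{\beta'}^{\beta/\beta'} .$$
This upgrades the convergence to $L^p(\Omega;C([0,T];C^\beta/\mathbb R))$, and hence gives the stated convergence of the velocities.

For regular pairs, the difference $g$ of two solutions with the same noise satisfies
$$\partial_tg+\tfrac12(u+\tilde u)\cdot\nabla g+a\mathcal L_\lambda[g]=\nu\Delta g .$$
By the maximum principle, $\operatorname{osc}g$ is nonincreasing. For $d=1$, differentiating in $x$ and applying Kato's inequality shows that $\|\partial_xg\|_{L^1}$ is nonincreasing. Both bounds survive uniform convergence. ∎

## 4. Proof of Theorem 2.3 and Corollary 2.4: Continuous Dependence and Rate of Convergence

Apply Lemma 3.5 to $P_jb$ and $P_jb'$, with a common sequence of positive viscosities tending to $\nu$. Letting $j\to\infty$ gives (2.2). Lemma 3.6 extends to $\nu,\nu'\in[0,1]$ in the same way. Passing through $h_{\nu,P_nb}$ and $h_{\nu',P_nb}$ then gives (2.3).

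For the corollary, take $\nu'=0$ in (2.3). Let $\nu\to0$ and then $n\to\infty$. If $s>0$, use $\|b-P_nb\|_{L^2}\le Cn^{-s}$ and choose $n$ of order $\nu^{-1/(72+12d)}$. The second term in (2.3) is then at most $C\nu^{1/8}$, and the first is also a positive power of $\nu$. ∎

## 5. Proof of Theorem 2.5: Vanishing Non-local Regularization

For regular pairs, $h^0(t)=S_{0,t}h_0$. Fix $\beta\in(2\lambda,\beta_s)$. By (3.3) and Appendix B,
$$\|h^a(t)-h^0(t)\|_\infty\le Ca\int_0^T[h^a(\sigma)]_\beta\,d\sigma .$$
The constant in Theorem 2.1 does not depend on $a$, so $\mathrm d_p(h^a,h^0)\le Ca$. This bound passes to limit solutions. ∎

## 6. Proof of Theorem 2.1: Bounds for Viscous Solutions

It suffices to consider $\max(2\lambda,1/2)<\beta<\beta_s$. Fix also $\beta'\in(\beta,\beta_s)$.

**Step 1** (Second differences). Let $\ell=2^{-j}$ with $j\ge1$. Let $e$ range over the vectors $\pm\ell e_i$, $1\le i\le d$. Put
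$$A_j=\max_{e,y}\{h(t,y+e)+h(t,y-e)-2h(t,y)\},\qquad r=\min(\ell^z,t),\qquad\tau=t-r .$$
On the interval $[\tau,t]$, let $Y$ be the largest $|\c\cdot|_*$-norm among the fields
$$\Phi(x,y+e)-\Phi(x,y),\qquad\Phi(x+e,y+e)-\Phi(x,y).$$
We have $\sqrt r\,\ell^s\le\ell^{\beta_s}$. So (3.5), (3.6) and Lemma 3.3 give $\|Y\|_p\le C\ell^{\beta'}$.

Suppose first that $r=\ell^z$. Use $\pi_y$ as a competitor in (3.2) at both points $y\pm e$. The two entropy terms exceed twice the one at $y$ by $\ell^2/r=\ell^{\beta_s}$ in total. By (3.9), the second difference of $S_{\tau,t}h(\tau)$ is at most $\ell^{\beta_s}+CY(1+X)$.

Suppose instead that $r=t$, so that $\tau=0$. Use the translates of $\pi_y$ by $\pm e$ as competitors. The entropy is unchanged, and the second difference is at most $2M\ell+CY(1+X)$.

In both cases, (3.3) and Appendix B give
$$\|A_j\|_p\le C2^{-j\beta'}+C\int_{(t-2^{-jz})_+}^t\big\|[h(\sigma)]_\beta\big\|_p\,d\sigma . \tag{6.1}$$

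**Step 2** (Regularity in space). Let $\omega_j=\max_{e,y}|h(t,y+e)-h(t,y)|$, with $e$ as above. By periodicity, $\omega_0=0$. The identity
$$2[h(y)-h(y+e)]=[h(y)-h(y+2e)]+[h(y+2e)+h(y)-2h(y+e)]$$
holds for both signs of $e$. It gives $\omega_j\le\frac12(\omega_{j-1}+A_j)$. Since $\beta<1$, iteration and binary expansion yield
$$[h(t)]_\beta\le C\sup_j2^{j\beta}\omega_j\le C\sum_{j\ge1}2^{j\beta}A_j .$$
Together with (6.1), this shows that
$$\big\|[h(t)]_\beta\big\|_p\le C+C\int_0^t(t-\sigma)^{-\beta/z}\big\|[h(\sigma)]_\beta\big\|_p\,d\sigma .$$
Here $\beta/z<1$, and the left side is bounded in $t$ by Appendix A. The singular Gronwall lemma gives $\sup_t\|[h(t)]_\beta\|_p\le C$.

**Step 3** (Regularity in time). Let $\phi=h(\tau)$ and $r=t-\tau$. By (3.2), $S\phi(y)$ lies between the $\pi_y$-mean and the $\mathcal N_y$-mean of $\phi+\Phi(\cdot,y)$. Moreover,
$$|\phi(x)-\phi(y)+\Phi(x,y)-m|\le[\phi]_{1/2}|x-y|^{1/2}+X(1+|x-y|).$$
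Hence (3.3), (3.8), (3.10) and Step 2 give
$$\|\operatorname{osc}(h(t)-h(\tau))\|_p\le Cr^{1/4}.$$
Interpolating with the bound of Step 2 for $\beta'$, we obtain
$$\big\|[h(t)-h(\tau)]_\beta\big\|_p\le Cr^{(1-\beta/\beta')/4}\qquad\text{for all }p.$$
Kolmogorov's criterion now gives (2.1). ∎

## 7. Proof of Theorem 2.6: Exact Regularity

The coefficient $b$ belongs to $H^s$ for all $s<s_0$, so finiteness follows from Theorem 2.2. For the lower bound, fix $z'>\frac23(2-s_0)$, and let $h=h_{\nu,P_nb}$ with $\nu>0$.

**Step 1** (Localization). Choose $0<s'<s<s_0$ and $0<\beta<\beta_s$. Let $\rho=t-\sigma$ and $q=\pi_0^{\sigma,t}(|x|^2)^{1/2}$. By (3.5) and Kolmogorov's criterion on the balls of radius $2^j$, the kernel on $[\sigma,t]$ satisfies
$$|\Phi(x,0)-\Phi(0,0)|\le Y\sqrt\rho\,(|x|^{s'}+|x|),\qquad\|Y\|_p\le C .$$
Inequality (3.11) then gives
$$q^2\le C\rho\,[h(\sigma)]_\beta\,q^\beta+C\rho^{3/2}Y(q^{s'}+q)+\mathcal R .$$
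Here $\mathcal R\ge0$ collects the term $d\nu$ and the $\mathcal N_0$-averages. Thus $\mathbb E\mathcal R\to0$ as $\nu\to0$, uniformly in $n$ and $\sigma$.

Solving for $q$ produces the powers $1/(2-\beta)$, $3/(4-2s')$ and $3/2$ of $\rho$. All three exceed $1/z'$ when $s'$ and $\beta$ are close enough to $s_0$ and $\beta_{s_0}$. Hence
$$\mathbb Eq\le C\rho^{1/z'}+o(1)\qquad\text{as }\nu\to0. \tag{7.1}$$
By translation invariance, the same bound holds at every endpoint $y$.

**Step 2** (Correlation with the noise). Let $0<|k|\le n$ and $r=c|k|^{-z'}$, where $c$ is small enough that $r\le t$. Put
$$Z_k=\langle e^{2\pi ik\cdot x},W(t)-W(t-r)\rangle ,$$
using the bilinear pairing. Then $\mathbb E|Z_k|^2=r$.

A Cameron–Martin shift of $W$ adds a potential to (1.2), and (3.3) gives the derivative of $h$ along this shift. Gaussian integration by parts therefore yields
$$\mathbb E\big[\hat h(t,k)Z_k\big]=\hat b(k)\int_{t-r}^t\int_{\mathbb T^d}\mathbb E\,\pi_y^{\sigma,t}\big(e^{2\pi ik\cdot(x-y)}\big)\,dy\,d\sigma .$$
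The real part of the integrand is at least $1-2\pi|k|\,\mathbb Eq$. By (7.1), this is at least $1/2$ if $c$ is small, independently of $k$, and $\nu$ is then small enough. The Cauchy–Schwarz inequality gives
$$\mathbb E|\hat h(t,k)|^2\ge\tfrac14\,r\,\hat b(k)^2=\tfrac c4\,|k|^{-d-2s_0-z'} .$$

By Theorem 2.2, this bound passes to the limit solution. Since $2s_0+\frac23(2-s_0)=2\beta_{s_0}$, the series $\sum_k|k|^{2\beta}\,\mathbb E|\hat h(t,k)|^2$ diverges for every $\beta>\beta_{s_0}$. ∎

## Appendix A. The Viscous Problem

Let $(\nu,b)$ be regular. Then $B$ is continuous in time and smooth in space, and $w=h-B$ solves
$$\partial_tw+\tfrac12|\nabla w+\nabla B|^2+a\,\mathcal L_\lambda[w+B]=\nu\Delta(w+B). \tag{A.1}$$
This semilinear parabolic equation has a unique local solution with bounded gradient, which is classical for $t>0$. The maximum principle for the differentiated equation gives
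$$\|\nabla w(t)\|_\infty\le C\exp\Big(C\sup_{\sigma\le T}\|B(\sigma)\|_{C^3}\Big).$$
So the solution is global, and its Lipschitz norm has moments of all orders. These moments may depend on the degree of $b$. They are used only to justify the Gronwall argument in Section 6.

With $V=-a\mathcal L_\lambda[h]$, the function $\Psi=e^{-w/2\nu}$ solves the linear equation
$$\partial_t\Psi=\nu\Delta\Psi-\nabla B\cdot\nabla\Psi+\frac1{2\nu}\Big(\tfrac12|\nabla B|^2-\nu\Delta B-V\Big)\Psi .$$
Let $\mathcal G$ be its positive continuous fundamental solution on $\mathbb R^d$ when $V=0$. For a Brownian path $\gamma$ independent of $W$, the product rule gives
$$\int_\tau^t\langle b(\cdot-\gamma_\sigma),dW_\sigma\rangle=B(t,\gamma_t)-B(\tau,\gamma_\tau)-\int_\tau^t\nabla B(\sigma,\gamma_\sigma)\circ d\gamma_\sigma .$$
With this identity, the Feynman–Kac and Girsanov formulas for $\mathcal G$ give the first line of (3.2), with a continuous version of $\Phi$.

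For a general continuous potential $V$,
$$\frac d{d\sigma}\int\mathcal G(t,y;\sigma,x)\Psi(\sigma,x)\,dx=-\frac1{2\nu}\int\mathcal G(t,y;\sigma,x)V(\sigma,x)\Psi(\sigma,x)\,dx .$$
Taking logarithms, we find $\frac d{d\sigma}S_{\sigma,t}h(\sigma)(y)=\pi_y^{\sigma,t}(V(\sigma,\cdot))$. Integration in $\sigma$ gives (3.3).

## Appendix B. On the Fractional Laplace Operator

Let $f$ be periodic and $\beta$-Hölder, with $2\lambda<\beta\le1$. The integral defining $\mathcal L_\lambda[f]$ converges absolutely, and it is nonnegative at a maximum of $f$. We have
$$|f(x)-f(x+e)|\le[f]_\beta\min(|e|,\sqrt d)^\beta,$$
$$|f(x)-f(x+e)-f(x')+f(x'+e)|\le2[f]_\beta\min(|e|,|x-x'|)^\beta .$$
Integrating both inequalities against $|e|^{-d-2\lambda}de$ gives
$$\|\mathcal L_\lambda[f]\|_\infty+[\mathcal L_\lambda[f]]_{\beta-2\lambda}\le C[f]_\beta .$$
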